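\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\Bdb}{\mathbb B}
\newcommand{\Cdb}{\mathbb C}
\newcommand{\Ndb}{\mathbb N}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}

\begin{document}

\title[Automorphisms of noncommutative analytic Toeplitz algebras]
{A characterization of the automorphisms of the noncommutative analytic Toeplitz algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
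We show that every algebra automorphism of the noncommutative analytic
Toeplitz algebra $\cL_d$, for $2 \leq d \leq \infty$, is a M\"obius
automorphism followed by an inner one. Thus the {\em quasi-inner}
automorphisms of Davidson and Pitts are inner, which settles a
question left open by their 1998 description of $\Aut(\cL_d)$. The
norm of an automorphism equals its completely bounded norm, and equals
the condition number of the element implementing its inner part. The
main tool is an asymptotic factorization, resembling that in the Banach
module characterization of $W^*$-modules. For the noncommutative disc
algebra the answer is the opposite: it has continuum many quasi-inner
automorphisms which are distinct modulo the inner ones.
\end{abstract}

\maketitle

\section{Introduction and Notation}

The {\em noncommutative analytic Toeplitz algebra} $\cL_d$ is the
weak* closed unital algebra generated by the $d$ left creation
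operators on the full Fock space. The norm closed unital algebra
$\cA_d$ generated by these operators is the {\em noncommutative disc
algebra}. Both were introduced by Popescu \cite{Po1,Po2}, and the
structure of $\cL_d$ was developed by Arias and Popescu \cite{AP}, and
by Davidson and Pitts \cite{DP1,DP2}. They play the roles of
$H^\infty$ and of the disc algebra in multivariable operator theory and
in free function theory.

The automorphisms of $H^\infty$ are the compositions with M\"obius maps
of the disc. Davidson and Pitts \cite{DP2} showed that an automorphism
of $\cL_d$ likewise induces a conformal automorphism of the unit ball
$\Bdb_d$ of $\Cdb^d$. Using a construction of Voiculescu \cite{Vo},
they also showed that each element of $\Aut(\Bdb_d)$ comes from a
unitarily implemented automorphism (see also \cite{Po3}). They called
the automorphisms which act trivially on the ball {\em quasi-inner}.
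Inner automorphisms are quasi-inner, and to complete the description
of $\Aut(\cL_d)$ one needs to know whether there are any others.

This question was taken up by Salomon, Shalit and Shamovich
\cite{SSS}. Their version of Cartan's uniqueness theorem shows that a
quasi-inner automorphism preserves the similarity class of each
irreducible matrix point of the noncommutative ball. For recent work
on isomorphisms of such function algebras see \cite{SSSS}. The
infinitesimal analogue of the question was settled by Huang and Ma
\cite{HM}, who showed that bounded derivations from $\cA_d$ into
$\cL_d$ are inner. To our knowledge the question itself has remained
open, as has the weaker question of whether automorphisms of $\cL_d$
must be completely bounded.

We prove that every algebra automorphism $\theta$ of $\cL_d$ or of
$\cA_d$, for $2 \leq d \leq \infty$, has the form
$$\theta(a) = f \, \alpha(a) \, f^{-1}, \qquad \textrm{with} \quad
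\Vert \theta \Vert = \Vert \theta \Vert_{cb} = \Vert f \Vert \, \Vert f^{-1} \Vert ,$$
where $\alpha$ is a M\"obius automorphism and $f$ is invertible in
$\cL_d$ (Theorem \ref{main}). So the quasi-inner automorphisms of
$\cL_d$ are exactly the inner ones. On the other hand, when $\theta$
is an automorphism of $\cA_d$ the element $f$ need not lie in $\cA_d$,
and this algebra has many quasi-inner automorphisms which are not inner
(Theorem \ref{outer}).

One step of our method parallels the characterization of $W^*$-modules by Blecher
and Kashyap \cite{BK}, which continues \cite{Bl}. They consider a dual
Banach module whose identity map factors asymptotically, through
contractive module maps $\phi_\alpha$ and $\psi_\alpha$, via the column
modules $C_n(M)$. Such a module acquires an inner product, namely the
weak* limit of $\phi_\alpha(y)^* \phi_\alpha(z)$, so that Banach space
information determines the matrix norms. We work in the
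other direction, and factor the column module over $\cL_d$
asymptotically through $\cL_d$ itself. An estimate in the Banach
algebra norm then becomes an estimate on Hilbert space, and this turns
a formal similarity into a true one. We state this step in the language of
\cite{BK}, but none of its theorems are needed.

In Section 2 we set up the factorization, and deduce that bounded
homomorphisms which are tangent to the identity are inner. In Section
3 we describe the automorphisms. In Section 4 the same factorization
is used to build outer automorphisms of $\cA_d$, and Section 5 contains
examples.

Throughout, $2 \leq d \leq \infty$, where $\infty$ means countably
infinite, and we write $\cL = \cL_d$ and $\cA = \cA_d$. Let $W$ be the
set of words in the letters $z_1, z_2, \ldots$ ($d$ of them), including
the empty word $1$, and let $|w|$ be the length of $w$. Let $F$ be the
algebra of formal series $a = \sum_{w \in W} \hat a(w) \, w$, and let
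$F_n$ be the ideal of series with no terms of degree less than $n$. A
{\em polynomial} is a series with finitely many terms. The Fock space
is $H = \ell^2(W) \subset F$, with norm $\Vert \cdot \Vert_2$, and
$H_n$ is its subspace of homogeneous elements of degree $n$.

We identify $\cL$ with the set of $a \in F$ for which there is a
constant $C$ with $\Vert a p \Vert_2 \leq C \Vert p \Vert_2$ for all
polynomials $p$. Such an $a$ acts on $H$ by left multiplication, and
the least $C$ is its operator norm $\Vert a \Vert$. Adjoints are taken
in $B(H)$. The algebra $\cA$ is the norm closure of the polynomials.
The following facts are standard \cite{Po2,DP1}.
\begin{itemize}
\item[(a)] We have $\Vert a \Vert_2 \leq \Vert a \Vert$. If $a \in H_n$ then
$\Vert a h \Vert_2 = \Vert a \Vert_2 \Vert h \Vert_2$ for $h \in H$, and so
$H_n \subset \cA$.
\item[(b)] For bounded nets in $\cL$, weak* convergence is convergence
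of each coefficient, and strong convergence is convergence in
$\Vert \cdot \Vert_2$.
\item[(c)] If $a \in \cL$ has homogeneous parts $a_n$, then the Fej\'er means
$\sigma_N(a) = \sum_{n < N} (1 - \frac{n}{N}) a_n$ satisfy
$\Vert \sigma_N(a) \Vert \leq \Vert a \Vert$. They converge to $a$
strongly, and in norm if $a \in \cA$. Hence the polynomials in $F_n$
are norm dense in $\cA \cap F_n$, and weak* dense in $\cL \cap F_n$.
\item[(d)] For each $\lambda$ in the open unit ball $\Bdb_d$ of
$\ell^2_d$, evaluation at $\lambda$ is a weak* continuous character
$\chi_\lambda$ of $\cL$. In particular $\chi_0(a) = \hat a(1)$.
\end{itemize}

Automorphisms are complex linear and multiplicative bijections, and no
continuity is assumed. An automorphism $\theta$ of $\cL$ or of $\cA$ is
{\em quasi-inner} if $\chi_\lambda \circ \theta = \chi_\lambda$ for all
$\lambda \in \Bdb_d$. We write $\Ad f$ for the map $a \mapsto f a f^{-1}$.
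An automorphism is {\em inner} if it is $\Ad f$ for an invertible $f$ in
the algebra concerned.

\section{An asymptotic factorization}

Everything rests on the lemma below. Set $w_n = z_1^n z_2$. For
$h \in H$ let $h_{\leq n}$ be the sum of the terms of $h$ of degree at
most $n$, and define
$$\phi_n(h) = h_{\leq n} \, w_n \in \cA .$$
For $x \in F$ define a function $\psi_n(x)$ on $W \times W$ by
$$\psi_n(x)(u,v) = \hat x(u w_n v) \quad \textrm{if} \; |u| + |v| \leq n ,$$
and $\psi_n(x)(u,v) = 0$ otherwise.

\begin{lemma} \label{fact}
\begin{itemize}
\item[(i)] For $h, k \in H$ we have
$\phi_n(h)^* \phi_n(k) = \langle k_{\leq n} , h_{\leq n} \rangle \, 1$. In
particular, if $p$ is a polynomial of degree at most $n$, then $p w_n$ is
$\Vert p \Vert_2$ times an isometry.
\item[(ii)] The map $\psi_n$ restricts to a contraction from $H$ to
$H \otimes H = \ell^2(W \times W)$.
\item[(iii)] If $x, y \in F$ and $|u| + |v| \leq n$, then
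$\psi_n(x w_n y)(u,v) = \hat x(u) \, \hat y(v)$. In particular,
$\psi_n(\phi_n(h) k) \to h \otimes k$ for all $h, k \in H$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $u$ and $u'$ be distinct words of length at most $n$. We claim that
neither of $u w_n$ and $u' w_n$ is an initial segment of the other. This
is clear if $|u| = |u'|$. If $|u| < |u'|$, then
$|u'| + 1 \leq |u| + n + 1 \leq |u'| + n$. So the letter in position
$|u| + n + 1$ is $z_2$ in $u w_n$, and is $z_1$ in $u' w_n$. This proves
the claim. Thus the isometries $u w_n$, for $|u| \leq n$, have mutually
orthogonal ranges, which gives (i).

Now suppose that $u w_n v = u' w_n v'$, where $|u| + |v| \leq n$. Then
also $|u'| + |v'| \leq n$, and the claim forces $u = u'$ and $v = v'$.
So the entries of $\psi_n(x)$ are distinct coefficients of $x$, giving
(ii). Also, only one product of terms contributes to the coefficient of
$u w_n v$ in $x w_n y$, giving (iii).
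\end{proof}

{\bf Remark.} To compare this with \cite{BK}, let $Y$ be the $w^*$-rigged
module of bounded columns $y = (y_u)_{u \in W}$ over $\cL$. The maps
$\phi_n$ extend to contractive right module maps
$\Phi_n(y) = \sum_{|u| \leq n} u w_n y_u$ from $Y$ to $\cL$, and
$\Phi_n(y)^* \Phi_n(y')$ converges weak* to the inner product
$\sum_u y_u^* y'_u$. The maps $\psi_n$ complete the factorization on the
induced Hilbert spaces, where $Y$ becomes $H \otimes H$ and $\cL$ becomes
$H$. Separating polynomials by a long word is itself a familiar device
in the study of free semigroup algebras.

\begin{proposition} \label{bdd}
Let $x$ and $y$ be nonzero formal series. Suppose that $x p y \in \cL$
and $\Vert x p y \Vert \leq C \Vert p \Vert$ for every polynomial $p$. Then
$x, y \in \cL$, and $\Vert x \Vert \, \Vert y \Vert \leq C$.
\end{proposition}

\begin{proof}
Let $h$ and $k$ be nonzero polynomials, and let $n \geq \deg h$. By
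Lemma \ref{fact} (i),
$$\Vert (x h) w_n (y k) \Vert_2 \leq \Vert x \phi_n(h) y \Vert \, \Vert k \Vert_2
\leq C \Vert h \Vert_2 \Vert k \Vert_2 .$$
Applying $\psi_n$, and using the other two parts of the lemma, we obtain
$$\sum_{|u| + |v| \leq n} |\widehat{xh}(u)|^2 \, |\widehat{yk}(v)|^2
\leq C^2 \Vert h \Vert_2^2 \Vert k \Vert_2^2 .$$
In the limit,
$\Vert x h \Vert_2 \Vert y k \Vert_2 \leq C \Vert h \Vert_2 \Vert k \Vert_2$.
Since $y \neq 0$, the choice $k = 1$ shows that $x \in \cL$. Similarly
the choice $h = 1$ shows that $y \in \cL$. Now take suprema over $h$
and $k$.
\end{proof}

The formal series to which this will be applied are produced one degree
at a time by the next lemma. It is related to the results on
derivations in \cite{HM}. The first half of the proof is the usual
circumcenter argument for affine isometric actions.

\begin{lemma} \label{der}
Let $\delta : W \to H$ be a bounded function with
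$\delta(uv) = \delta(u) v + u \delta(v)$ for all $u, v \in W$. Then there
exists $c \in H$ with $\delta(w) = c w - w c$ for all $w \in W$.
\end{lemma}

\begin{proof}
Let $G$ be the free group on the letters $z_i$, so that
$H \subset \ell^2(G)$. For $w \in W$ define a surjective affine isometry of
$\ell^2(G)$ by
$$\rho_w(\xi) = w \xi w^{-1} + \delta(w) w^{-1} .$$
The hypothesis on $\delta$ gives $\rho_u \rho_v = \rho_{uv}$. Hence the
bounded set $O = \{ \rho_w(0) : w \in W \}$ satisfies $\rho_u(O) \subset O$
for each $u \in W$. A nonempty bounded subset of a Hilbert space lies in
a unique closed ball of least radius. Let $c$ and $r$ be the center and
radius of this ball for $O$. The corresponding ball for $\rho_u(O)$ has
center $\rho_u(c)$ and radius $r$. But $\rho_u(O)$ also lies in the ball of
radius $r$ about $c$. So $\rho_u(c) = c$, that is, $\delta(u) = c u - u c$.

It remains to show that $c(x) = 0$ for $x \in G \setminus W$. Choose $i$
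such that the reduced word $x$ does not end in $z_i^{-1}$. If
$w \in z_i W$, then $x w$ is reduced and is not in $W$. Its coefficient
in $cw - wc \in H$ therefore vanishes, and so $c(x) = c(w^{-1} x w)$. The
element $z_i^{-1} x z_i$ is not the identity, so there is a
$j \in \{ 1, 2 \}$ such that it is not a power of $z_j$. The words
$w = z_i z_j^n$, for $n \in \Ndb$, then give pairwise distinct conjugates
$w^{-1} x w$. Since $c \in \ell^2(G)$, it follows that $c(x) = 0$.
\end{proof}

We can now prove a form of Cartan's uniqueness theorem. Surjectivity
is not assumed in it.

\begin{theorem} \label{cartan}
Let $\theta : \cA \to \cL$ be a bounded unital homomorphism with
$\theta(z_i) - z_i \in F_2$ for all $i$. Then there is an invertible
$f \in \cL$ with $\chi_0(f) = 1$ such that $\theta = \Ad f$ on $\cA$.
Moreover,
$\Vert \theta \Vert = \Vert \theta \Vert_{cb} = \Vert f \Vert \, \Vert f^{-1} \Vert$.
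\end{theorem}

\begin{proof}
We construct elements $c_m \in H_m$, and bounded unital homomorphisms
$\theta_m : \cA \to \cL$, such that
\begin{equation} \label{ind}
\theta_1 = \theta, \qquad \theta_m(z_i) - z_i \in F_{m+1}, \qquad
\theta_m = \Ad (e^{c_m}) \circ \theta_{m+1} .
\end{equation}
Given $\theta_m$ and a word $w$, let $\delta(w)$ be the homogeneous part of
$\theta_m(w)$ of degree $|w| + m$. Multiplying out, we see that
$\theta_m(w) = w + \delta(w)$ modulo $F_{|w|+m+1}$, and that
$\delta(uv) = \delta(u) v + u \delta(v)$. Also
$\Vert \delta(w) \Vert_2 \leq \Vert \theta_m(w) \Vert \leq \Vert \theta_m \Vert$.
By Lemma \ref{der}, $\delta(w) = c_m w - w c_m$ for some $c_m \in H$.
Comparing degrees, we may replace $c_m$ by its homogeneous part of degree
$m$. Then $c_m \in \cA$, so $\theta_{m+1} = \Ad(e^{-c_m}) \circ \theta_m$ is a
bounded unital homomorphism. Modulo $F_{m+2}$,
$$\theta_{m+1}(z_i) = (1 - c_m)(z_i + c_m z_i - z_i c_m)(1 + c_m) = z_i .$$
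This completes the induction.

Since $e^{c_m} \in 1 + F_m$, each coefficient of
$e^{c_1} e^{c_2} \cdots e^{c_m}$ is eventually constant in $m$. Let
$f \in 1 + F_1$ be the limit, which is invertible in $F$. By (\ref{ind}),
$\theta(z_i) = f z_i f^{-1}$ modulo $F_m$ for every $m$. Hence
$\theta(p) = f p f^{-1}$ in $F$ for every polynomial $p$.

So far there has been no control on $\Vert \theta_m \Vert$, or on the size
of $f$. This is supplied by Proposition \ref{bdd}, which shows that $f$
and $f^{-1}$ are in $\cL$, and that
$\Vert f \Vert \Vert f^{-1} \Vert \leq \Vert \theta \Vert$. By continuity
$\theta = \Ad f$ on $\cA$, and therefore
$\Vert \theta \Vert_{cb} \leq \Vert f \Vert \Vert f^{-1} \Vert$.
\end{proof}

\section{Automorphisms of $\cL_d$}

\subsection{M\"obius automorphisms}

We recall the automorphisms of \cite{Vo,DP2}, with enough detail to
cover the case $d = \infty$. If $U$ is a unitary on $H_1$, then
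conjugation by $\oplus_n \, U^{\otimes n}$ gives an automorphism
$\alpha_U$ of $\cL$ and of $\cA$, with $\alpha_U(v) = Uv$ for $v \in H_1$.

For $0 \leq r < 1$ put $\kappa = \sqrt{1 - r^2} \, (1 + r z_1)^{-1}$, and
$$S_1 = (z_1 + r)(1 + r z_1)^{-1}, \qquad S_i = \kappa z_i \quad (i \geq 2).$$
The operator $z_1$ is a unilateral shift with wandering space
$K = \Cdb 1 \oplus \bigoplus_{i \geq 2} z_i H$. In the one variable model for
this shift, $S_1$ is a Blaschke factor and $\kappa$ is the normalized
kernel function at its zero. So $S_1$ is an isometry, and multiplication
by $\kappa$ maps $K$ isometrically onto $\ker S_1^*$. Hence the $S_i$ are
isometries with mutually orthogonal ranges, and these ranges are
orthogonal to the unit vector $\kappa$. The $S_i$ generate $\cA$, since
$z_1 = (S_1 - r)(1 - r S_1)^{-1}$ and $z_i = \kappa^{-1} S_i$. Therefore the
vectors $S_w \kappa$, where $S_w$ is the word $w$ evaluated at $(S_i)$,
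form an orthonormal basis of $H$. Conjugation by the unitary
$w \mapsto S_w \kappa$ is an automorphism $\beta_r$ of $\cL$ and of $\cA$,
with $\beta_r(z_i) = S_i$.

\begin{definition}
A {\em M\"obius automorphism} is an element of the group generated by the
$\alpha_U$ and the $\beta_r$.
\end{definition}

M\"obius automorphisms are completely isometric and weak* continuous.
On the characters $\chi_\lambda$, the $\alpha_U$ and $\beta_r$ act as the
usual generators of $\Aut(\Bdb_d)$. Note that
$\chi_0(\beta_r \alpha_U(z_i)) = r \langle U z_i , z_1 \rangle$. Thus for each
$\lambda \in \Bdb_d$ there is a M\"obius automorphism $\beta$ with
$\chi_0 \circ \beta = \chi_\lambda$.

\subsection{Automatic continuity}

If $a \in \cL$ has lowest nonzero homogeneous part $a_m$, then
$\Vert a^n \Vert \geq \Vert a_m^n \Vert_2 = \Vert a_m \Vert_2^n$. So $\cL$ and
$\cA$ have no nonzero quasinilpotents, and are semisimple. Johnson's
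theorem \cite{Jo} states that a homomorphism from a Banach algebra onto a
semisimple Banach algebra is bounded. Hence all automorphisms of $\cL$
and of $\cA$ are bounded.

Weak* continuity of the automorphisms of $\cL$ is proved in \cite{DP2},
using the fact that the fibers of the character space over the open
ball are singletons. That fact fails for $d = \infty$ \cite{DHS}, so we
give a different argument, valid for all $d$. The first step is the
projection method of Helson and Lowdenslager \cite{HL}.

\begin{lemma} \label{modmap}
Let $J$ be a right ideal of $\cL$, and let $T : J \to \cL$ be a bounded
right $\cL$-module map. Then
$\Vert T(a) \Vert_2 \leq 3 \Vert T \Vert \, (\Vert a \Vert \Vert a \Vert_2)^{1/2}$
for all $a \in J$.
\end{lemma}

\begin{proof}
Let $a \neq 0$ and $t > 0$. Let $E = \{ (\xi, t a \xi) : \xi \in H \}$, a
closed subspace of $H \oplus H$, and let $E_0$ be the part of $E$ where
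$\xi \in F_1$. The projection of $(1, ta)$ onto $E \ominus E_0$ has the form
$\zeta = (b, t a b)$, where $b \in H$ has constant term $1$. We have
$$1 + \Vert b - 1 \Vert_2^2 = \Vert b \Vert_2^2 \leq \Vert \zeta \Vert^2
\leq 1 + t^2 \Vert a \Vert_2^2 .$$
If $w$ is a nonempty word then $\zeta w \in E_0$, and so $\zeta w \perp \zeta$.
Right multiplications by distinct letters are isometries with orthogonal
ranges. It follows that the vectors $\zeta w$, for $w \in W$, are mutually
orthogonal. That is,
$$\Vert b p \Vert_2^2 + t^2 \Vert a b p \Vert_2^2 = \Vert \zeta \Vert^2 \Vert p \Vert_2^2$$
for all polynomials $p$. Therefore $b \in \cL$, and
$$\Vert a b \Vert \leq t^{-1} + \Vert a \Vert_2, \qquad
\Vert 1 - b \Vert_2 \leq t \Vert a \Vert_2 .$$
Since $T(a) = T(ab) + T(a)(1 - b)$, we deduce that
$$\Vert T(a) \Vert_2 \leq \Vert T \Vert \,
\big( t^{-1} + \Vert a \Vert_2 + t \Vert a \Vert \Vert a \Vert_2 \big) .$$
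Now take $t = (\Vert a \Vert \Vert a \Vert_2)^{-1/2}$, and use
$\Vert a \Vert_2 \leq \Vert a \Vert$.
\end{proof}

\begin{proposition} \label{wstar}
Every automorphism $\theta$ of $\cL$ is weak* continuous.
\end{proposition}

\begin{proof}
Call a sequence in $\cL$ {\em null} if it is bounded and converges to $0$
in $\Vert \cdot \Vert_2$. Define $D_i(a) = \sum_v \hat a(z_i v) \, v$. As an
operator this is $z_i^*(a - \chi_0(a))$, so $D_i$ is a bounded map on $\cL$.
Its restriction to $\ker \chi_0$ is a right module map. Put
$$\chi = \chi_0 \circ \theta, \qquad J = \ker \chi, \qquad
T_i = \theta^{-1} \circ D_i \circ \theta .$$
Then $T_i(1) = 0$, and $T_i$ restricts to a bounded right module map on the
ideal $J$. By Lemma \ref{modmap}, $T_i$ preserves null sequences from $J$.

We claim that $\chi(a_n) \to 0$ for each null sequence $(a_n)$. If not,
then after passing to a subsequence and rescaling we may assume that
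$\chi(a_n) = 1$. Let $x = \theta^{-1}(z_1)$, so that $x \in J$ and
$T_1(x) = 1$. Since $a_n \to 0$ strongly, $(a_n x)$ is a null sequence in
$J$. The sequence $b_n = T_1(1 - a_n)$ is bounded, and since
$1 - a_n \in J$ we have
$$b_n x = T_1((1 - a_n) x) = 1 - T_1(a_n x) \to 1$$
in $\Vert \cdot \Vert_2$. A weak* cluster point $b$ of $(b_n)$ then satisfies
$b x = 1$. This contradicts $\chi(x) = 0$, and proves the claim.

As $T_i(a) = T_i(a - \chi(a) 1)$, it follows that $T_i$ preserves all null
sequences in $\cL$. The coefficient of $z_{i_1} \cdots z_{i_n}$ in $\theta(a)$ is
$$\chi_0 (D_{i_n} \cdots D_{i_1} \theta(a)) = \chi (T_{i_n} \cdots T_{i_1} a) .$$
So each coefficient of $\theta(a)$ is a linear functional of $a$ which is
strongly continuous on bounded sets, and hence is weak* continuous. By
(b) and the Krein--Smulian theorem, $\theta$ is weak* continuous.
\end{proof}

\subsection{The characterization}

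\begin{theorem} \label{main}
Let $2 \leq d \leq \infty$, let $\cB$ be either $\cL_d$ or $\cA_d$, and let
$\theta$ be an automorphism of $\cB$. Then there are a unique M\"obius
automorphism $\alpha$, and a unique invertible $f \in \cL_d$ with
$\chi_0(f) = 1$, such that
$$\theta(a) = f \alpha(a) f^{-1}, \qquad a \in \cB .$$
We have
$\Vert \theta \Vert = \Vert \theta \Vert_{cb} = \Vert f \Vert \, \Vert f^{-1} \Vert$,
and $\theta$ is quasi-inner if and only if $\alpha$ is the identity.
\end{theorem}

\begin{proof}
We know that $\theta$ is bounded, and that it is weak* continuous if
$\cB = \cL$. Let $\chi = \chi_0 \circ \theta$ and $\lambda = (\chi(z_i))_i$. Since
$\chi$ is contractive on $H_1$, we have $\Vert \lambda \Vert \leq 1$.

Suppose that $\Vert \lambda \Vert = 1$. Then $v = \sum_i \bar\lambda_i z_i$ is an
isometry in $\cA$ with $\chi(v) = 1$. For each $n$ the binomial series for
$y_n = (1 - v)^{1/n}$ converges absolutely in $\cA$, and $\chi(y_n) = 0$. Thus
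$\theta(1 - v) = \theta(y_n)^n \in F_n$ for all $n$. So $\theta(1 - v) = 0$,
which is absurd. Hence $\lambda \in \Bdb_d$, and $\chi = \chi_\lambda$ on $\cB$
by continuity.

Choose a M\"obius automorphism $\beta$ with $\chi_0 \circ \beta = \chi_\lambda$,
and set $\theta' = \theta \circ \beta^{-1}$. Both $\theta'$ and its inverse fix
$\chi_0$, and so they map words of length $n$ into $F_n$. By (c) and
continuity, they preserve $\cB \cap F_n$. For $v \in H_1$ let $Uv$ be the
homogeneous part of $\theta'(v)$ of degree one. The part of $\theta'(v^n)$ of
degree $n$ is $(Uv)^n$, so that
$$\Vert U v \Vert_2^n \leq \Vert \theta'(v^n) \Vert
\leq \Vert \theta' \Vert \, \Vert v \Vert_2^n, \qquad n \in \Ndb .$$
Hence $U$ is a contraction. The operator obtained in the same way from
the inverse of $\theta'$ is a contraction too, and it is the inverse of $U$
because both maps preserve $\cB \cap F_2$. So $U$ is unitary.

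Let $\alpha = \alpha_U \circ \beta$. Then
$\theta \circ \alpha^{-1} = \theta' \circ \alpha_U^{-1}$ sends $z_i$ into
$z_i + F_2$. By Theorem \ref{cartan} it equals $\Ad f$ on $\cA$, for an
invertible $f \in \cL$ with $\chi_0(f) = 1$. If $\cB = \cL$, the equality
extends to $\cL$ by weak* continuity. Since $\alpha$ is a complete isometry
which preserves $\cA$, the norm formula follows from Theorem \ref{cartan}.

For uniqueness, suppose that $\Ad f \circ \alpha = \Ad f' \circ \alpha'$, and
let $g = (f')^{-1} f$. Then $\Ad g = \alpha' \circ \alpha^{-1}$ is isometric on
$\cA$, so Proposition \ref{bdd} gives
$\Vert g \Vert_2 \Vert g^{-1} \Vert_2 \leq 1$. Both $g$ and $g^{-1}$ have constant
term $1$, and this forces $g = 1$. Thus $f = f'$ and $\alpha = \alpha'$.

If $\alpha$ is the identity then $\theta$ is clearly quasi-inner. Conversely,
if $\theta$ is quasi-inner then $\chi_{t \lambda}(\theta(z_i) - z_i) = 0$ for all
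$\lambda \in \Bdb_d$ and $|t| \leq 1$. Expanding in powers of $t$ shows that
$\theta(z_i) - z_i \in F_2$. By Theorem \ref{cartan} and uniqueness, $\alpha$ is
the identity.
\end{proof}

By the last assertion, the M\"obius group acts faithfully on the ball,
and so it may be identified with $\Aut(\Bdb_d)$ as in \cite{DP2}.

\begin{corollary}
For $2 \leq d \leq \infty$, every quasi-inner automorphism of $\cL_d$ is inner,
and
$$\Aut(\cL_d) \cong \Inn(\cL_d) \rtimes \Aut(\Bdb_d) .$$
Every automorphism of $\cL_d$ or of $\cA_d$ is completely bounded, and is
implemented by an invertible operator on the Fock space. Every
automorphism of $\cA_d$ extends uniquely to an automorphism of $\cL_d$.
\end{corollary}

\section{The noncommutative disc algebra}

By Theorem \ref{main}, the quasi-inner automorphisms of $\cA$ are the maps
$\Ad f$, for invertible $f \in \cL$ with $f \cA f^{-1} = \cA$. We now show that
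such an $f$ need not belong to $\cA$. The plan is one used for
$C^*$-algebras (see e.g.\ \cite{Ph}): we take infinite products along a
nontrivial central sequence. The point is to find such a sequence inside
$\cA$.

\subsection{Central sequences}

Let $\cT$ be the $C^*$-algebra generated by $\cA$ in $B(H)$, and let $\cJ$ be
the intersection over $n$ of the weak* closures of $\cA \cap F_n$ in
$\cT^{**}$. Left multiplication by $z_i$ or by $z_i^*$ maps
$\cA \cap F_{n+1}$ into $\cA \cap F_n$. So $\cJ$ is a weak* closed left ideal of
$\cT^{**}$, and $\cJ = \cT^{**} P$ for a projection $P \in \cJ$. This is the
structure projection of Davidson, Katsoulis and Pitts \cite{DKP}.

The next lemma is a relative of Read's theorem that $B(\ell^2)$ is a free
semigroup algebra \cite{Re,Da}. The factorization of Section 2 gives a
direct proof of the form that we need.

\begin{lemma} \label{proj}
There is a state $\omega$ of $\cT$, and a central projection $e$ of $\cT^{**}$,
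with $e \in \cJ$ and $\omega(e) = 1$.
\end{lemma}

\begin{proof}
Let $(v_n)$ be a sequence of words in which every word, including the empty
one, occurs infinitely often. We construct polynomials $a_n \in F_n$ which are
isometries, such that the isometries $V_n = a_n v_n$ satisfy
\begin{equation} \label{chain}
V_{n+1} H \subset V_n H, \qquad \Vert V_n V_{n+1} - V_{n+1} \Vert \leq 1/n .
\end{equation}
Begin with $a_1 = z_1$, and suppose that $a_n$ has been chosen. As $V_n$ is an
isometry with no constant term, the vectors $V_n^j 1$ are orthonormal. Let
$M = 2n^2$ and $p = M^{-1/2} \sum_{j=1}^M V_n^j$. Then $\Vert p \Vert_2 = 1$, and
$\Vert V_n p - p \Vert_2 = 1/n$. Put $a_{n+1} = p w_N$, where $N$ exceeds both $n$
and the degree of $V_n p$. By Lemma \ref{fact} (i), $a_{n+1}$ is an isometry, and
$$\Vert V_n a_{n+1} - a_{n+1} \Vert = \Vert (V_n p - p) w_N \Vert = 1/n .$$
Since $a_{n+1} \in V_n \cA$, both parts of (\ref{chain}) follow.

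If $m > n$, the unit vector $\xi_m = V_m 1$ lies in $V_{n+1} H$, and so
$\Vert V_n \xi_m - \xi_m \Vert_2 \leq 1/n$. Let $\omega$ be a weak* cluster point of
the vector states of the $\xi_m$ on $\cT$. Then $|\omega(V_n) - 1| \leq 1/n$ for
all $n$. Let $\pi$ be the normal extension to $\cT^{**}$ of the GNS
representation of $\omega$, and let $\xi$ be its cyclic vector.

Fix a word $v$. Let $a \in \cT^{**}$ be a weak* cluster point of the subsequence
of $(a_n)$ on which $v_n = v$. Then $a \in \cJ$, so that $a = aP$. Also
$\Vert a \Vert \leq 1$ and $\omega(a v) = 1$. Therefore
$$1 = \langle \pi(a) \pi(P) \pi(v) \xi , \xi \rangle
\leq \Vert \pi(P) \pi(v) \xi \Vert .$$
Hence $\pi(P)$ fixes the unit vector $\pi(v) \xi$ for every word $v$, and so it
fixes the closure of $\pi(\cA) \xi$. In particular $\pi(P) \xi = \xi$, and so
$$\pi(\cT^{**}) \xi = \pi(\cJ) \xi \subset \overline{\pi(\cA) \xi} .$$
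Thus $\pi(P)$ is the identity operator. Let $e$ be the central projection with
$\ker \pi = \cT^{**}(1 - e)$. Then $\omega(e) = 1$, and $e = eP \in \cJ$.
\end{proof}

\begin{lemma} \label{cent}
There is a sequence of invertible elements $u_n$ of $\cA$ such that
$u_n - 1 \in F_n$, $\Vert u_n - 1 \Vert \geq 1/2$, $\Vert u_n^{\pm 1} \Vert \to 1$, and
$\Vert u_n a - a u_n \Vert \to 0$ for every $a \in \cA$.
\end{lemma}

\begin{proof}
Fix $n$, and let $r = \min(n,d)$. By Lemma \ref{proj} and Goldstine's theorem,
$e$ is the weak* limit of a net in the unit ball of $\cA \cap F_n$. Along this
net, the real affine map
$$k \mapsto \big( k - k^*, \; k z_1 - z_1 k, \; \ldots, \; k z_r - z_r k, \;
\omega(k) - 1 \big) \in \cT^{r+1} \oplus \Cdb$$
converges weakly to $0$, because $e$ is selfadjoint and central and
$\omega(e) = 1$. By Mazur's theorem there is a contraction $k_n \in \cA \cap F_n$
for which each of these entries has norm at most $1/n$.

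Let $u_n = e^{i k_n}$, and let $h_n$ be the real part of $k_n$ in $\cT$. Then
$u_n - 1 \in F_n$. Since $\Vert k_n - h_n \Vert \to 0$, we have
$\Vert u_n^{\pm 1} - e^{\pm i h_n} \Vert \to 0$, and so
$\Vert u_n^{\pm 1} \Vert \to 1$. Since $\omega(h_n) \to 1$ we have
$\Vert h_n \Vert \to 1$, and so $\Vert u_n - 1 \Vert \to 2 \sin(1/2) > 1/2$.
Finally, the bounded sequence $(k_n)$ asymptotically commutes with each $z_i$,
and hence with each element of $\cA$. The same is then true of $(u_n)$. It
remains to discard finitely many terms.
\end{proof}

\subsection{Outer automorphisms}

\begin{theorem} \label{outer}
Let $2 \leq d \leq \infty$ and $K > 1$. There are continuum many quasi-inner
automorphisms of $\cA_d$, of norm at most $K^2$, which are pairwise distinct
modulo the inner automorphisms of $\cA_d$. In particular, $\cA_d$ has
quasi-inner automorphisms which are not inner.
\end{theorem}

\begin{proof}
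We choose a subsequence $g_m = u_{n_m}$ of the sequence in Lemma \ref{cent}. For
a finite set $R \subset \Ndb$, write $g_R$ for the product of the $g_m$ with
$m \in R$, taken in increasing order of $m$, with $g_\emptyset = 1$. By that lemma
and (c), the $n_m$ may be chosen recursively so that:
\begin{itemize}
\item[(1)] $\prod_m \max ( \Vert g_m \Vert , \Vert g_m^{-1} \Vert ) \leq K$;
\item[(2)] $\Vert g_m a g_m^{-1} - a \Vert \leq 2^{-m}$ and
$\Vert g_m^{-1} a g_m - a \Vert \leq 2^{-m}$, whenever $a = g_R^{-1} z_i g_R$ with
$i \leq \min(m,d)$ and $R \subset \{ 1, \ldots, m-1 \}$;
\item[(3)] $\Vert \sigma_{n_{m+1}}(g_m - 1) \Vert \geq 1/4$.
\end{itemize}
For any $S \subset \Ndb$, let $f_{S,m} = g_{S \cap \{ 1, \ldots, m \}}$. Each factor
in (1) is at least $1$, so the $f_{S,m}$ and their inverses have norm at most $K$.
Their coefficients are eventually constant in $m$, since $g_m \in 1 + F_{n_m}$. So
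they converge weak* to mutually inverse elements $f_S$ and $f_S^{-1}$ of $\cL$, of
norm at most $K$.

Fix $i$. For $m \geq i$, condition (2) gives
\begin{align*}
\Vert f_{S,m} z_i f_{S,m}^{-1} - f_{S,m-1} z_i f_{S,m-1}^{-1} \Vert & \leq K^2 \, 2^{-m}, \\
\Vert f_{S,m}^{-1} z_i f_{S,m} - f_{S,m-1}^{-1} z_i f_{S,m-1} \Vert & \leq 2^{-m} .
\end{align*}
These two sequences therefore converge in $\cA$. Comparing coefficients, their
limits are $f_S z_i f_S^{-1}$ and $f_S^{-1} z_i f_S$. Hence $\Ad f_S$ restricts to an
automorphism of $\cA$ of norm at most $K^2$. It is quasi-inner, since each
$\chi_\lambda$ is a character of $\cL$.

Let $S \neq S'$, and let $m$ be the least element of their symmetric difference,
say $m \in S$. With $g = f_{S,m-1} = f_{S',m-1}$, we have
$g^{-1}(f_S - f_{S'}) = g_m - 1$ modulo $F_{n_{m+1}}$. Applying the contraction
$\sigma_{n_{m+1}}$, and using (3), we find that
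$\Vert f_S - f_{S'} \Vert \geq 1/(4K)$.

Suppose that $\Ad f_{S'} = \Ad f_S \circ \Ad y$ on $\cA$, with $y$ invertible in $\cA$.
We may assume that $\chi_0(y) = 1$. By the uniqueness in Theorem \ref{main},
$f_{S'} = f_S y \in f_S \cA$. The space $f_S \cA$ is separable, and the $f_{S'}$ are
uniformly separated, so for fixed $S$ this can happen for only countably many $S'$.
Thus the automorphisms $\Ad f_S$ fall into continuum many classes modulo the inner
ones.
\end{proof}

\section{Examples}

\begin{itemize}
\item[(1)] Theorem \ref{main} computes the norm of any automorphism. For example, if
$0 < r < 1$ then $\Ad(1 - r z_1)$ has norm $(1+r)/(1-r)$, on $\cL$ and on $\cA$.

\item[(2)] A substitution may be trivial on all scalar points and still fail to define
a bounded homomorphism. For $t \neq 0$ there is no bounded unital homomorphism
$\cA_2 \to \cL_2$ with
$$z_1 \mapsto z_1 + t (z_1 z_2 - z_2 z_1), \qquad z_2 \mapsto z_2 .$$
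By Theorem \ref{cartan}, such a map would be $\Ad f$ with $f$ commuting with $z_2$, so
that $f$ is a power series in $z_2$. The coefficients of $z_2^j z_1 z_2^k$ in
$f z_1 f^{-1}$, for $j, k \in \{ 0, 1 \}$, then form a matrix of rank one. For the
substitution above, this matrix has determinant $t^2$.

\item[(3)] Two letters are needed in Section 2. If $d = 1$ then $x = 1 - z_1$ and
$y = \sum_{n \geq 0} z_1^n$ satisfy $x p y = p$ for all polynomials $p$, but $y$ is
unbounded.

\item[(4)] For finite $d$, regard $\cL_d$ as the algebra of bounded noncommutative
functions on the ball of strict row contractions, as in \cite{SSS}. A quasi-inner
automorphism satisfies $\theta(a)(X) = f(X) a(X) f(X)^{-1}$. It therefore preserves the
similarity class of every matrix point $X$, irreducible or not. The similarity depends
analytically on $X$, and its condition number is at most $\Vert \theta \Vert$.

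\item[(5)] Given $\theta = \Ad f \circ \alpha$ in $\Aut(\cL)$, let ${}_\theta \cL$ be the
bimodule $\cL$ with its left action twisted by $\theta$. The map $y \mapsto f^{-1} y$ is a
completely bounded bimodule isomorphism of ${}_\theta \cL$ onto ${}_\alpha \cL$. The latter
is a $w^*$-rigged module in the sense of \cite{BK}, with a completely contractive left
action. So each algebra automorphism of $\cL$ yields, after renorming, a dual operator
bimodule.
\end{itemize}

\end{document}
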